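\documentclass[12pt,reqno]{article}
\usepackage[a4paper,width=170mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hH}{\widehat{H}}

\begin{document}
\title{Area Law and Stable Topological Order from Gapped Reflection Positive Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
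\maketitle

\begin{abstract}
We study gapped quantum spin systems on $\Z^d$ that are reflection positive in every coordinate direction. Frustration-freeness is not assumed, and a bounded ground state degeneracy is allowed. In every dimension $d\geq2$, we prove that the ground states obey the entanglement area law for arbitrary regions. We also prove that three properties are equivalent: uniqueness of the periodic ground state, local topological quantum order (LTQO), and stability of the gap and the degeneracy under all weak local perturbations. The main step is an exponential bound on the finite-size correction to the ground state energy, obtained by treating the length of the torus as a real parameter.
\end{abstract}

\section{Introduction}
The theory of topological phases rests on three expectations about a gapped Hamiltonian. Its ground states should be locally indistinguishable unless several phases coexist, their entanglement should obey an area law, and the gap should survive weak perturbations. Most rigorous results in these directions concern frustration-free Hamiltonians, and they take the LTQO condition or a local gap as a further hypothesis \cite{BHM10,MZ13,AAG22}.

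Zhao and Liu \cite{ZL25} proposed \emph{reflection positivity} (RP) as a model-independent source of such properties. For a frustration-free Hamiltonian with RP, they showed that nondegeneracy on the sphere is equivalent to LTQO on the disk. A magnetic field already destroys frustration-freeness, whereas RP holds for large families of frustrated models, among them Heisenberg antiferromagnets and toric codes in a field. In this paper, we establish all three expectations from RP and the gap.

We consider interactions that are reflection positive for all coordinate hyperplanes between lattice sites. We call such an interaction gapped if, on large tori of aspect ratio at most $2$, it has a uniform gap above at most $N$ asymptotically degenerate states. Our first result compares systems of different sizes.

\begin{thmalpha}[Theorems \ref{thm:energy} and \ref{thm:local}, Proposition \ref{prop:simplex}, informal]
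For a gapped reflection positive interaction, the periodic ground states on $\Z^d$ form a simplex with at most $N$ vertices. On a torus, the finite-size correction to the ground state energy and the splitting of the ground states are exponentially small. On any box that leaves a margin of width $w$ in each direction, a ground state of the torus agrees with a periodic ground state up to an error $\mathrm{poly}(\mathrm{volume})\,e^{-cw}$.
\end{thmalpha}

The area law follows from the gap in one dimension \cite{Has07} and, by a recent theorem, in two dimensions \cite{OAI26a}. To our knowledge it is open for $d\geq3$. The general results there need further input on the density of states \cite{Mas09}, the specific heat \cite{BC15}, or the compatibility of ground states of different sizes \cite{Cho14}. The first two also lose a logarithmic factor.

\begin{thmalpha}[Theorem \ref{thm:area}]
For every gapped reflection positive interaction in dimension $d\geq2$, there is a constant $C$ such that
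\[ S(X)\leq C|\partial X| \]
for every finite $X\subset\Z^d$ and every periodic ground state. The same bound holds for the ground state vectors on the tori above.
\end{thmalpha}

The stability theorems of \cite{BHM10,MZ13} use frustration-freeness to bound a perturbation by the unperturbed Hamiltonian. We derive such a bound from RP. This gives a frustrated counterpart of the criterion of \cite{ZL25}, together with its consequence for stability.

\begin{thmalpha}[Theorem \ref{thm:stability}, informal]
For a gapped reflection positive interaction, the following are equivalent:
\begin{enumerate}
\item There is only one periodic ground state;
\item The ground states on tori satisfy LTQO with exponentially small error;
\item The gap and the degeneracy are stable under all weak local perturbations.
\end{enumerate}
All three hold if the ground state on tori is nondegenerate.
\end{thmalpha}
\noindent The perturbations need not be reflection positive or periodic.

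The proofs use RP in two ways. First, a state on a torus can be cut into slabs, and each slab can be glued to its mirror image, without raising the energy. This is a form of the inequality of Kennedy, Lieb and Shastry \cite{KLS88} and of the chessboard estimate \cite{FILS78}. It transports low-energy states between tori, provided that the finite-size correction to the \emph{total} energy is small compared with the gap. A priori, that correction is as large as the surface.

Second, RP gives a positive spatial transfer operator, and we use it to prove that the correction is exponentially small. Each eigenvector of this operator carries an energy density, and the gap forces these densities to be nearly equal. The energy density is then insensitive to a small, non-integer change of the length, and this bounds the correction. Spatial transfer operators go back to Suzuki \cite{Suz85}. They are central to the recent proof of the Haldane gap \cite{OAI26b}, which uses a continuous-time version, and to its extensions \cite{Lu26,Gro26}; Tasaki \cite{Tas26} uses them to study uniqueness of ground states of chains. Those works start from a finite-size purity estimate, whereas we start from the gap and have no such estimate available.

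We do not prove a gap for any particular model, and our constants depend on the interaction in a non-explicit way. The bound on the degeneracy excludes fracton models. We also do not know whether the boundary algebras of \cite{ZL25} or the approach to Haag duality in \cite{NPW26} extend to the present setting.

Section \ref{sec:RP} contains the definitions and the cutting inequality. Section \ref{sec:energy} treats the ground state energy, and Section \ref{sec:local} the local structure of the ground states. The area law is proved in Section \ref{sec:area} and stability in Section \ref{sec:stability}. Examples are given in Section \ref{sec:examples}.

\section{Reflection positivity}\label{sec:RP}
In this section, we fix the setting and explain how RP moves states from one torus to another. Throughout, $d\geq2$, and each site of $\Z^d$ carries $\mathbb{C}^q$ with its standard basis. We write $\fA_X$ for the algebra of operators supported in $X$, and $\|\rho-\nu\|_X$ for the trace norm of the difference of the marginals of two states on $X$. Distances are taken in the maximum norm. A \emph{box} is a product of intervals, whose cardinalities are its \emph{sides}. \emph{Periodic} means invariant under the translations $\tau_x$, $x\in2\Z^d$.

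\subsection{Gapped reflection positive interactions}
A \emph{mirror} is a hyperplane $x_i=k+\frac12$ with $k\in\Z$. Its reflection $\theta$ defines an anti-linear $*$-automorphism $\Theta$, which moves an operator by $\theta$ and conjugates its matrix entries. Two adjacent parallel mirrors compose to a translation by $2$.

\begin{definition}\label{def:RP}
A \textbf{reflection positive interaction} is a periodic family of self-adjoint operators $\varPhi_x$, supported in the cubes $x+\{0,1\}^d$, with the following property. For each of the $d$ mirrors that bisect the cube,
\begin{equation}\label{eq:RP}
\varPhi_x=\Theta(K)\otimes\I+\I\otimes K-\sum_j\Theta(O_j)\otimes O_j,
\end{equation}
where $K=K^\dagger$ and the finitely many $O_j$ are supported in one half of the cube.
\end{definition}

Every $\Theta$ then permutes the $\varPhi_x$. An interaction that is reflection positive in the sense of \cite{ZL25} for all mirrors takes this form once each term is shared equally among the unit cubes containing its support.

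A \emph{torus} $L=(L_1,\dots,L_d)$ is the lattice $\prod_i\Z/L_i\Z$ with even sides $L_i\geq4$. Put $|L|=\prod_iL_i$ and $\ell=\ell(L)=\min_iL_i$. We call $L$ \emph{balanced} if $\max_iL_i\leq2\ell$. A box of $\Z^d$ with sides at most $L_i$ is identified with its image in $L$. Let $H_L=\sum_{x\in L}\varPhi_x$, with lowest eigenvalue $E_0(L)$, and set
\[ e=\lim_{\ell\to\infty}\frac{E_0(L)}{|L|},\qquad \hH_L=H_L-e|L|. \]
By the \emph{energy} of a state $\rho$ on $L$ we mean $\rho(\hH_L)$.

Let $h=2^{-d}\sum_{x\in\{0,1\}^d}\varPhi_x$. If we restrict a periodic state $\omega$ to a box and close the box into a torus $L$, its energy is $(\omega(h)-e)|L|+O(|L|/\ell)$. Hence $\omega(h)\geq e$. We denote by $\cG$ the set of periodic states with $\omega(h)=e$, the \emph{periodic ground states}. It is nonempty, since it contains the limit points of translation averages of ground states on tori.

\begin{definition}\label{def:gap}
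The interaction is \textbf{gapped} if there are $\gamma>0$, $N<\infty$ and $\delta_\ell\downarrow0$ such that, on every sufficiently large balanced torus,
\[ \mathrm{spec}(H_L-E_0(L))\subseteq[0,\delta_\ell]\cup[\gamma,\infty), \]
and the spectral projection $\Pi_L$ of the first interval has rank at most $N$.
\end{definition}

From now on, $\varPhi$ is gapped and reflection positive. The constants $C,c>0$ depend only on $\varPhi$ and may change from line to line. Whenever $\Pi_L$ appears, $L$ is balanced and sufficiently large; in particular $\delta_\ell\leq\gamma/4$.

\subsection{Cutting and doubling}
Let $\Sigma$ be a slab of width $a\geq2$ in a torus, bounded by two mirrors normal to the direction $i$. Its \emph{double} $D(\Sigma)=\Sigma\cup\theta\Sigma$ is the torus in which the $i$-th side is replaced by $2a$. The two mirrors induce the same map $\Theta$ on $D(\Sigma)$. For a state $\rho$ with marginal $\rho_\Sigma$, let $\rho^\Sigma$ be the canonical purification
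\begin{equation}\label{eq:purification}
\rho^\Sigma(\Theta(A)\otimes B)=\Tr\big(\rho_\Sigma^{1/2}B\rho_\Sigma^{1/2}A^\dagger\big),\qquad A,B\in\fA_\Sigma.
\end{equation}
This is a pure state on $D(\Sigma)$ that agrees with $\rho$ on $\Sigma$. It is reflection positive, and it is \emph{$\Theta$-invariant} in the sense that $\rho^\Sigma(\Theta(A))=\overline{\rho^\Sigma(A)}$ for all $A$.

\begin{lemma}\label{lem:cut}
Cut $L$ into at least two parallel slabs $\Sigma$ of width at least $2$. Then every state $\rho$ on $L$ satisfies
\[ \rho(\hH_L)\geq\frac12\sum_\Sigma\rho^\Sigma(\hH_{D(\Sigma)}). \]
\end{lemma}
\begin{proof}
Put $F_\sigma(A)=\Tr(\sigma^{1/2}A\sigma^{1/2}A^\dagger)$. For $A,B$ supported in different slabs $\Sigma,\Sigma'$, we claim that
\begin{equation}\label{eq:KLS}
|\rho(A\otimes B)|\leq\tfrac12F_{\rho_\Sigma}(A)+\tfrac12F_{\rho_{\Sigma'}}(B).
\end{equation}
Suppose first that the state on $\Sigma\cup\Sigma'$ is pure. In Schmidt bases, $\rho(A\otimes B)=\sum_{a,b}\sqrt{p_ap_b}A_{ab}B_{ab}$ and $F_{\rho_\Sigma}(A)=\sum_{a,b}\sqrt{p_ap_b}|A_{ab}|^2$, so \eqref{eq:KLS} holds. In general, attach a purifying system to $\Sigma'$. The function $\sigma\mapsto F_\sigma(B\otimes\I)$ is concave \cite{Lie73} and invariant under unitaries of the purifying system. Averaging over these unitaries bounds it by $F_{\rho_{\Sigma'}}(B)$, which proves the claim.

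Now compare the two sides of the lemma term by term. The constants agree because $|L|=\frac12\sum_\Sigma|D(\Sigma)|$. The terms inside a slab, and the terms $K$ and $\Theta(K)$ of \eqref{eq:RP} at each cut, contribute equally to both sides. A term $-\Theta(O_j)\otimes O_j$ between $\Sigma$ and $\Sigma'$ corresponds on the right to $-\frac12F_{\rho_\Sigma}(\Theta(O_j))-\frac12F_{\rho_{\Sigma'}}(O_j)$, and \eqref{eq:KLS} applies.
\end{proof}

Applying the lemma in each direction in turn gives the following.

\begin{corollary}\label{cor:chess}
Divide each side of $L$ into at least two intervals of length at least $2$. For each resulting box $Q$, let $D(Q)$ be the torus tiled by $Q$ and its $2^d-1$ mirror images. For every state $\rho$ on $L$, there are pure states $\rho^Q$ on $D(Q)$, with marginal $\rho_Q$ on $Q$ and the reflected marginal on each mirror image, such that
\[ \rho(\hH_L)\geq2^{-d}\sum_Q\rho^Q(\hH_{D(Q)}). \]
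\end{corollary}

\begin{corollary}\label{cor:fold}
For every $\omega\in\cG$ and every torus $L$, there is a pure state on $L$ of energy at most $0$ that agrees with $\omega$ on a box with sides $L_i/2$. In particular, $E_0(L)\leq e|L|$.
\end{corollary}
\begin{proof}
The state $\omega$ gives a state of energy $O(n^{d-1})$ on the torus $nL$. Cut this torus into $(2n)^d$ boxes with sides $L_i/2$. One of the doubled states has energy at most $O(1/n)$. There are finitely many such boxes up to translations in $2\Z^d$, so we may pass to a limit as $n\to\infty$.
\end{proof}

\section{Ground State Energy of a Reflection Positive Hamiltonian}\label{sec:energy}
In this section, we show that the inequality $E_0(L)\leq e|L|$ is sharp up to an exponentially small error.

\subsection{Spectral filters}
We need two standard consequences of the gap; compare \cite{HK06}. We include the proof because the splitting $\delta_\ell$ must not enter the errors.

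\begin{lemma}\label{lem:filter}
Write $\Pi=\Pi_L$, and let $r\geq1$.
\begin{itemize}
\item[(1)] If $B\in\fA_Y$ and the support of $A$ is at distance $r$ from $Y$, then
\[ \|\Pi A\Pi^\perp B\Pi\|\leq C|Y|e^{-cr}\|A\|\|B\|. \]
\item[(2)] Let $A$ be self-adjoint and supported in a box $X$. There is a self-adjoint $\widetilde A$, supported in the $r$-neighborhood $X^{+r}$ and independent of $L$, such that
\[ \|\widetilde A\Pi-\Pi A\Pi\|\leq C|X|e^{-cr}\|A\| \]
whenever the sides of $X^{+r}$ are smaller than $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume $\|A\|=\|B\|=1$. For an interval $J$, let $\chi_J$ be the convolution of its indicator with the Gaussian density of variance $1/r$. At distance at least $\gamma/4$ from the endpoints, $\chi_J$ is within $2e^{-cr}$ of the indicator. Moreover, $\chi_J(E)=\int f_J(t)e^{itE}dt$ with $|f_J(t)|\leq\min(|J|,|t|^{-1})e^{-t^2/2r}$. Put $B_J=\int f_J(t)B(t)\,dt$, where $B(t)=e^{itH_L}Be^{-itH_L}$. If $H_L\psi=E\psi$, then
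\[ B_J\psi=\chi_J(H_L-E)B\psi,\qquad (B_J)^\dagger\psi=\chi_J(E-H_L)B^\dagger\psi. \]
We apply this to the at most $N$ eigenvectors that span the range of $\Pi$.

(1) For $J=[\gamma/2,2\|H_L\|+\gamma]$, the norms of $B_J\Pi-\Pi^\perp B\Pi$ and $\Pi B_J$ are at most $Ce^{-cr}$. The Lieb--Robinson bound \cite{NSY19} reads $\|[A,B(t)]\|\leq C|Y|(e^{v|t|}-1)e^{-r}$. Splitting the integral at $|t|=r/2v$ gives $\|[A,B_J]\|\leq C|Y|e^{-cr}$. So, up to the stated error, $\Pi A\Pi^\perp B\Pi$ equals $\Pi AB_J\Pi$, then $\Pi B_JA\Pi$, and then $0$.

(2) For $J=[-\gamma/2,\gamma/2]$, we have $\|A_J\Pi-\Pi A\Pi\|\leq Ce^{-cr}$. Define $\widetilde A$ like $A_J$, but keep only the terms of the Hamiltonian supported in $X^{+r}$. By the Lieb--Robinson bound, this changes $A(t)$ by at most $C|X|e^{v|t|-r}$. Split the integral as before.
\end{proof}

\subsection{The spatial transfer operator}
Fix $L_2,\dots,L_d$, and let $H^{(m)}$ be the Hamiltonian of the torus with $L_1=2m$. We view this torus as a ring of layers. Let $J_x$ be the sum of the terms whose cubes lie in the layers $x$ and $x+1$. By \eqref{eq:RP},
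\[ J_x=\overline{K^\sigma}\otimes\I+\I\otimes K^\sigma-\sum_j\overline{O^\sigma_j}\otimes O^\sigma_j, \]
where $\sigma\in\{0,1\}$ is the parity of $x$ and the bar denotes complex conjugation. Set $u_0=\frac12J_1+J_2+\frac12J_3$, and let $u_y$ be its translate by $2y$ layers. Then $H^{(m)}=\sum_{y\in\Z/m\Z}u_y$, and $u_0$ is invariant under the mirror between the layers $2$ and $3$.

\begin{proposition}\label{prop:transfer}
For every $\beta>0$, there are a summable family $\lambda_k>0$ and real numbers $\varepsilon_k$, independent of $m$, with the following properties. Put $Z(\beta,p)=\sum_k\lambda_k^p$, and let $\E_p$ and $\Var_p$ refer to the probability weights $\lambda_k^p/Z(\beta,p)$.
\begin{itemize}
\item[(1)] For integers $m\geq2$, $Z(\beta,m)=\Tr\,e^{-\beta H^{(m)}}$.
\item[(2)] For \emph{real} $p\geq3$, $\partial_\beta\log Z(\beta,p)=-p\,\E_p\varepsilon$.
\item[(3)] For integers $3\leq y\leq m-3$, the Gibbs state of $H^{(m)}$ satisfies
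\[ \Var_m\varepsilon\leq\langle u_0u_y\rangle_\beta-\langle u_0\rangle_\beta^2. \]
\end{itemize}
\end{proposition}
\begin{proof}
Let $\Omega_\sigma$ be the space of finite sequences of times $0<s_1<\dots<s_k<1$, each marked by an index $j$ of the family $O_j^\sigma$. Equip it with Lebesgue measure in the times and counting measure in $k$ and the marks. For $\xi\in\Omega_0$ and $\eta\in\Omega_1$, let $U_\beta(\xi,\eta)$ be the following time-ordered product on one layer. It contains $O_j^0$ at the points of $\xi$, $\overline{O_j^1}$ at the points of $\eta$, and $\exp(-\beta s(K^0+\overline{K^1}))$ for each remaining subinterval of $[0,1]$, of length $s$. For an operator $A$ on one layer, define the kernel
\[ t[A](\xi,\eta)=\beta^{(|\xi|+|\eta|)/2}\,\Tr\big(A\,U_\beta(\xi,\eta)\big). \]
Locally uniformly in $\beta$, this kernel and its $\beta$-derivatives grow at most exponentially in $|\xi|+|\eta|$, while the simplex of $k$ times has volume $1/k!$. Thus $t[A]$ is a Hilbert--Schmidt operator that depends smoothly on $\beta$. The operator $T=t[\I]t[\I]^\dagger$ on $L^2(\Omega_0)$ is positive and of trace class.

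Expand $e^{-\beta H^{(m)}}$ in a Dyson series in the terms $\overline{O_j^\sigma}\otimes O_j^\sigma$. For given times and marks on each bond of the ring, the trace factorizes over the layers. An odd layer with $A$ inserted contributes the kernel of $t[A]$. An even layer sees the complex conjugate operators, and contributes the kernel of $t[\overline A]^\dagger$. Hence $\Tr\,e^{-\beta H^{(m)}}=\Tr\,T^m$.

For operators on the layers $1,\dots,4$, define a linear map by
\[ A=A_1\otimes A_2\otimes A_3\otimes A_4\longmapsto \check A=t[A_1]\,t[\overline{A_2}]^\dagger\,t[A_3]\,t[\overline{A_4}]^\dagger. \]
It sends $\Theta(A)=\overline{A_4}\otimes\overline{A_3}\otimes\overline{A_2}\otimes\overline{A_1}$ to $\check A^\dagger$. So the image $\check u$ of $u_0$ is self-adjoint and of trace class. The same expansion gives
\begin{equation}\label{eq:insert}
\Tr\big(u_0e^{-\beta H^{(m)}}\big)=\Tr\big(\check uT^{m-2}\big),\qquad
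\Tr\big(u_0u_ye^{-\beta H^{(m)}}\big)=\Tr\big(\check uT^{y-2}\check uT^{m-y-2}\big).
\end{equation}
Let $\lambda_k$ be the nonzero eigenvalues of $T$, with multiplicity. Take matrix entries in corresponding orthonormal eigenvectors, and put $\varepsilon_k=\check u_{kk}/\lambda_k^2$. Then (1) holds, and $\langle u_0\rangle_\beta=\E_m\varepsilon$. The last trace in \eqref{eq:insert} equals $\sum_{k,l}|\check u_{kl}|^2\lambda_l^{y-2}\lambda_k^{m-y-2}$. Keeping only the terms with $k=l$ proves (3).

For real $p\geq3$, the differentiability of Schatten norms gives $\partial_\beta\Tr\,T^p=p\sum_kT'_{kk}\lambda_k^{p-1}$, where $T'=\partial_\beta T$. For integer $p\geq3$, this derivative also equals $-p\sum_k\check u_{kk}\lambda_k^{p-2}$, by (1) and \eqref{eq:insert}. Therefore all moments of the finite signed measure
\[ \sum_k(\lambda_kT'_{kk}+\check u_{kk})\lambda_k\,\delta_{\lambda_k} \]
on $[0,\|T\|]$ vanish, and the measure is zero. Integrating $\lambda^{p-3}$ against it proves (2).
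\end{proof}

\subsection{Finite-size corrections}

\begin{lemma}\label{lem:variance}
Let $L$ be a large balanced torus with $L_1=2n$. There is $\beta_0\geq e^{c\ell}$ such that $\Var_n\varepsilon\leq C\beta_0^{-6}$ for all $\beta\in[\beta_0,\beta_0^2]$.
\end{lemma}
\begin{proof}
Call $y\in\Z/n\Z$ \emph{far} if its distance from $0$ is at least $n/(5N^2)$. By Lemma \ref{lem:filter}(1), there is $c_0>0$ such that $\|\Pi_Lu_0\Pi_L^\perp u_y\Pi_L\|\leq Ce^{-c_0\ell}$ for far $y$.

Consider the values $\beta_0=\exp(6^{-a}c_0\ell)$ for $a=1,\dots,N+1$. The intervals $(\beta_0^{-3},\beta_0^{-1/2})$ are disjoint and lie below $\gamma$, so one of them contains no eigenvalue of $H_L-E_0(L)$. Fix this $\beta_0$, and note that $e^{-c_0\ell}\leq\beta_0^{-6}$. For $\beta\geq\beta_0$, let $\sigma$ be the Gibbs state conditioned on $H_L-E_0(L)\leq\beta_0^{-3}$. It differs from the Gibbs state by at most $2q^{|L|}e^{-\sqrt{\beta_0}}$ in norm. Thus, for far $y$,
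\begin{equation}\label{eq:g}
\langle u_0u_y\rangle_\beta-\langle u_0\rangle_\beta^2\leq g(y)+C\beta_0^{-6},\qquad g(y)=\mathrm{Re}\,\sigma(u_0\Pi_Lu_y)-\sigma(u_0)^2.
\end{equation}

The state $\sigma$ is periodic and commutes with $H_L$. So the mean of $g$ over $\Z/n\Z$ is
\[ \bar g=n^{-2}\big(\sigma(H_L^2)-\sigma(H_L)^2\big)\leq\beta_0^{-6}. \]
Diagonalizing the translation on the range of $\Pi_L$ shows that $g_0=g-\bar g$ has at most $N^2$ nonzero Fourier coefficients. With the uniform probability $\mathbb P$ on $\Z/n\Z$, and because $g_0$ has mean zero,
\[ \|g_0\|_\infty^2\leq N^2\|g_0\|_2^2\leq N^2\|g_0\|_\infty\|g_0\|_1\leq2N^2\|g_0\|_\infty^2\,\mathbb P(g_0\leq0). \]
Hence $\mathbb P(g_0\leq0)\geq1/(2N^2)$, and $g(y)\leq\bar g$ for some far $y$. Now apply \eqref{eq:g} and Proposition \ref{prop:transfer}(3).
\end{proof}

\begin{theorem}\label{thm:energy}
For every torus $L$, balanced or not,
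\[ 0\leq e|L|-E_0(L)\leq C|L|e^{-c\ell}. \]
\end{theorem}
\begin{proof}
The first inequality is Corollary \ref{cor:fold}. For the second, we may assume that $\ell$ is large. Suppose first that $L$ is balanced, with $L_1=2n$, and take $\beta_0$ from Lemma \ref{lem:variance}. The function
\[ \phi_\beta(p)=\log\sum_k(\lambda_k/\lambda_{\max})^p \]
is nonnegative, nonincreasing and convex. For $\beta\geq1$ and integers $m\geq2$, we have $|\log Z(\beta,m)|\leq C\beta m|L|/n$. Since $\log\lambda_{\max}=\lim_mm^{-1}\log Z(\beta,m)$, it follows that $\phi_\beta(n-1)\leq C\beta|L|$.

Set $\eta=(\beta_0^2|L|)^{-1}$ and $p=n+\eta$, and let $\beta\in[\beta_0,\beta_0^2]$. By convexity,
\begin{equation}\label{eq:convex}
0\leq\phi_\beta(n)-\phi_\beta(p)\leq\eta\,\phi_\beta(n-1)\leq C\beta/\beta_0^2.
\end{equation}
In particular, the probability weights for $p$ are at most $C$ times those for $n$. Consider
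\[ f(\beta)=\frac{\log Z(\beta,n)}n-\frac{\log Z(\beta,p)}p=\frac{\eta\,\phi_\beta(n)}{np}+\frac{\phi_\beta(n)-\phi_\beta(p)}p. \]
By \eqref{eq:convex}, $f(\beta_0)\leq C/\beta_0$. Proposition \ref{prop:transfer}(2) and Lemma \ref{lem:variance} give
\[ |f'(\beta)|=|\E_p(\varepsilon-\E_n\varepsilon)|\leq C\,\E_n|\varepsilon-\E_n\varepsilon|\leq C\beta_0^{-3}. \]
Therefore $f(\beta_0^2)\leq C/\beta_0$. Since $f(\beta)\geq\eta\phi_\beta(n)/(np)$, we obtain
\begin{equation}\label{eq:phi}
\phi_\beta(n)/\beta\leq C|L|^3/\beta_0\qquad\text{at }\beta=\beta_0^2.
\end{equation}

Let $L'$ be obtained from $L$ by doubling $L_1$. As $\phi_\beta(2n)\geq0$,
\[ \phi_\beta(n)\geq\log Z(\beta,n)-\tfrac12\log Z(\beta,2n)\geq\beta\big(\tfrac12E_0(L')-E_0(L)\big)-|L|\log q. \]
Together with \eqref{eq:phi}, this yields
\[ \frac{E_0(L')}{|L'|}-\frac{E_0(L)}{|L|}\leq Ce^{-c\ell}. \]
The same holds in every direction. Doubling the sides one at a time, from the shortest to the longest, leads from $L$ to $2L$ through balanced tori. We iterate and sum the errors to get $e-E_0(L)/|L|\leq Ce^{-c\ell}$.

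For a general torus, divide each side into at least two intervals with lengths in $[\ell/2,\ell]$. The doubles of the resulting boxes are balanced, with sides at least $\ell$. Corollary \ref{cor:chess} finishes the proof.
\end{proof}

On balanced tori, the theorem gives
\begin{equation}\label{eq:gap}
\hH_L\geq\gamma\Pi_L^\perp-Ce^{-c\ell},\qquad\Pi_L\hH_L\Pi_L\leq\delta_\ell.
\end{equation}

\section{Local indistinguishability of ground states}\label{sec:local}
In this section, we compare the ground states of different tori. The basic observation is that, by Theorem \ref{thm:energy}, the doubled states in Lemma \ref{lem:cut} and Corollary \ref{cor:chess} have almost nonnegative energy. So each of them has low energy if the original state does.

For a self-adjoint local operator $A$, let $m_L(A)$ be the largest eigenvalue of $\Pi_LA\Pi_L$ on the range of $\Pi_L$.

\begin{lemma}\label{lem:match}
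The limit $m(A)=\lim_{\ell\to\infty}m_L(A)$ exists. If $A$ is supported in a box with sides at most $\ell/4$, then $|m_L(A)-m(A)|\leq Ce^{-c\ell}\|A\|$.
\end{lemma}
\begin{proof}
Let $\|A\|=1$. Let $L,L'$ be balanced tori whose sides differ by at most $2$, and let $\ell$ be the smallest of all their sides. Take $\widetilde A$ from Lemma \ref{lem:filter}(2) with $r=\lfloor\ell/10\rfloor$. It is supported in a box $Q$ with sides $L_i'/2$. Let $\psi$ be a unit eigenvector of $\Pi_LA\Pi_L$ in the range of $\Pi_L$, with eigenvalue $a=m_L(A)$. Then $\|(\widetilde A-a)\psi\|\leq Ce^{-c\ell}$.

Cut $L$ into $2^d$ boxes, one of which is $Q$, and let $\varphi$ be the vector of the pure state $\psi^Q$ on $D(Q)=L'$. By Corollary \ref{cor:chess} and Theorem \ref{thm:energy}, its energy is at most $2^d\delta_\ell+Ce^{-c\ell}$. So $\|\Pi_{L'}\varphi\|\geq\frac12$ by \eqref{eq:gap}. The two states agree on $Q$, and hence $\|(\widetilde A-a)\varphi\|=\|(\widetilde A-a)\psi\|$. Applying $\Pi_{L'}$ and the adjoint of Lemma \ref{lem:filter}(2) gives
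\[ \|(\Pi_{L'}A\Pi_{L'}-a)\Pi_{L'}\varphi\|\leq Ce^{-c\ell}. \]
Thus $m_{L'}(A)\geq m_L(A)-Ce^{-c\ell}$, and the same holds with $L$ and $L'$ exchanged.

Starting from any balanced torus, repeatedly increase a shortest side by $2$. This sequence stays balanced and eventually visits all cubic tori. It takes at most $d$ steps at each value of $\ell$, so the errors sum to $Ce^{-c\ell}$.
\end{proof}

Choose a sequence of cubic tori along which the rank of $\Pi_L$ is a constant $N'$ and, in suitable bases, $\Pi_LA\Pi_L$ converges to a matrix $\pi(A)\in M_{N'}(\mathbb C)$ for every local $A$. Let $\cG_0$ be the set of states $\Tr(\sigma\pi(\cdot))$, where $\sigma$ is a density matrix. This is a compact convex set, and $\max_{\nu\in\cG_0}\nu(A)=m(A)$.

Let $\rho$ be a state of energy at most $\eta\geq0$ on a balanced torus, and let $X$ be a box with sides at most $\ell/4$. We claim that
\begin{equation}\label{eq:small}
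\min_{\nu\in\cG_0}\|\rho-\nu\|_X\leq C\big(\sqrt\eta+e^{-c\ell}\big).
\end{equation}
Indeed, by \eqref{eq:gap}, $\rho$ is within this distance of a state $\rho'$ supported in $\Pi_L$. By Lemma \ref{lem:match}, $\rho'(A)\leq m(A)+Ce^{-c\ell}\|A\|$ for self-adjoint $A\in\fA_X$. The minimax theorem now gives \eqref{eq:small}.

The function $m$ is periodic, so the set $\cG_0$ is invariant under $2\Z^d$. Its linear span has finite dimension, and restriction to a large enough cube is injective on this span. Hence there is $r_0$ such that
\begin{equation}\label{eq:rigid}
\|\nu-\nu'\|\leq C\|\nu-\nu'\|_{X_0}\qquad\text{for all }\nu,\nu'\in\cG_0\text{ and all cubes }X_0\text{ of side }r_0.
\end{equation}

\begin{proposition}\label{prop:simplex}
We have $\cG_0=\cG$, and the following statements hold.
\begin{itemize}
\item[(1)] Every $\omega\in\cG$ is $\Theta$-invariant and reflection positive for every mirror.
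\item[(2)] $\cG$ is a simplex with at most $N$ vertices. For $A,B$ as in Lemma \ref{lem:filter}(1), each vertex $\omega$ satisfies $|\omega(AB)-\omega(A)\omega(B)|\leq C|Y|e^{-cr}\|A\|\|B\|$.
\item[(3)] $\|\hH_L\Pi_L\|\leq Ce^{-c\ell}$.
\end{itemize}
\end{proposition}
\begin{proof}
We first prove (1) and (2) for $\cG_0$. A state $\omega\in\cG_0$ is a limit of states $\rho_L$ supported in $\Pi_L$. Cut $L$ into two equal slabs along a given mirror, and double the slab on a fixed side of it. The energies of the doubled states tend to zero. By \eqref{eq:small}, any limit point $\nu$ of these states lies in $\cG_0$. It is $\Theta$-invariant and reflection positive, and it agrees with $\omega$ on a half-space. By \eqref{eq:rigid}, $\nu=\omega$. This proves (1).

In particular, all states in $\cG_0$ are periodic, so $\pi\circ\tau_x=\pi$ for $x\in2\Z^d$. Lemma \ref{lem:filter}(1) gives $\|\pi(AB)-\pi(A)\pi(B)\|\leq C|Y|e^{-cr}\|A\|\|B\|$. For arbitrary local $A,B$, we deduce
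\[ \pi(A)\pi(B)=\lim_{x\to\infty}\pi(A\tau_x(B))=\pi(B)\pi(A). \]
The range of $\pi$ is therefore a commutative unital $*$-algebra. Its characters, composed with $\pi$, are the vertices of $\cG_0$. This proves (2).

Periodicity gives $\pi(h)\geq e$. Also $\Tr\,\pi(h)=\lim\Tr(\Pi_LH_L)/|L|=N'e$. So $\pi(h)=e$, which means $\cG_0\subseteq\cG$. Lemma \ref{lem:match} applied to $\pm h$ gives $\|\Pi_L(h-e)\Pi_L\|\leq Ce^{-c\ell}$, and summing over translates proves (3). Finally, by Corollary \ref{cor:fold}, every $\omega\in\cG$ is a limit of states of energy at most $0$ on cubic tori. Thus $\omega\in\cG_0$ by \eqref{eq:small}.
\end{proof}

We now extend \eqref{eq:small} to boxes that almost fill the torus, and to tori of any shape. No gap is assumed on these tori.

\begin{theorem}\label{thm:local}
Let $L$ be any torus, and let $1\leq w\leq\ell/4$ be an integer. Let $\rho$ be a state on $L$ of energy at most $\eta\geq0$. Then, for every box $X$ with sides at most $L_i-w$,
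\begin{equation}\label{eq:local}
\min_{\nu\in\cG}\|\rho-\nu\|_X\leq C|L|^C\big(\sqrt\eta+e^{-cw}\big).
\end{equation}
If $w\geq r_0$, then for every $\omega\in\cG$ and every cube $X_0$ of side $r_0$,
\begin{equation}\label{eq:pinned}
\|\rho-\omega\|_X\leq C|L|^C\big(\sqrt\eta+e^{-cw}\big)+C\|\rho-\omega\|_{X_0}.
\end{equation}
\end{theorem}
\begin{proof}
We may assume that $w$ is large and that $X$ has sides $L_i-w$. Put $M=4\max_iL_i$. We enlarge the torus step by step, without changing the marginal on $X$. Suppose that the current $i$-th side is $L_i'<M$. Cut out a slab of width $\min(M/2,L_i'-w)$ that contains $X$, and pass to its double. The new side is at least $\min(M,\frac32L_i')$. The other slab has width at least $w$. So, by Lemma \ref{lem:cut} and Theorem \ref{thm:energy}, an energy bound $\eta'$ is replaced by $2\eta'+CM^de^{-cw}$.

After $O(\log M)$ steps, we reach the cubic torus of side $M$ with energy at most $CM^C(\eta+e^{-cw})$. Now \eqref{eq:small} gives \eqref{eq:local}.

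For \eqref{eq:pinned}, choose a box $X'\supseteq X_0$ with sides $L_i-w$, and let $\nu,\nu'$ be minimizers in \eqref{eq:local} for $X,X'$. The intersection of the two boxes contains a cube of side $r_0$. Apply \eqref{eq:rigid} to $\nu,\nu'$ on this cube, and to $\nu',\omega$ on $X_0$.
\end{proof}

\section{The Entanglement Area Law}\label{sec:area}
In this section, we prove the area law. Theorem \ref{thm:local} lets us purify a large box by a thin shell, since the box almost fills a torus. Comparing systems of different sizes in order to bound entropy is also the idea of \cite{Cho14,SM16}. For a general region we need a finer estimate, in which the surface terms cancel between scales and the errors are summable. A cancellation over scales of a different kind is used in \cite{OAI26a}.

We write $S(X)$ for the von Neumann entropy of a marginal, $S(X|Y)=S(X\cup Y)-S(Y)$, and $I(X:Y)=S(X)-S(X|Y)$. Let $\partial_iX$ be the set of lattice edges in direction $i$ with exactly one endpoint in $X$, and let $\partial X=\bigcup_i\partial_iX$. Changing a region by $n$ sites changes its entropy by at most $n\log q$.

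\subsection{Entropy of boxes and plates}
Fix a vertex $\omega$ of $\cG$. Entropies without a subscript refer to $\omega$. For a large integer $j$, put
\[ R=2^j,\qquad t=t_j=8j^2,\qquad w=t/4. \]
We write $a\lesssim b$ if $a\leq b+Ct^2R^{d-2}$, and $a\approx b$ if $a\lesssim b\lesssim a$. In this subsection, the boxes and slabs whose entropy we take are unions of cells $2x+\{0,1\}^d$. The entropy of such a box depends only on its sides. Let $p_i(s,a)$ be the entropy of the \emph{plate} with side $s$ in direction $i$ and side $a$ in all other directions.

We use tori with sides between $t$ and $R^{d+2}$. A \emph{model} of $\omega$ on such a torus is a pure state of energy at most $O(R^{-\infty})$ that agrees with $\omega$ up to $O(R^{-\infty})$ on some cube of side $r_0$. Models exist by Corollary \ref{cor:fold}. Since $e^{-cw}=O(R^{-\infty})$, a model agrees with $\omega$ up to $O(R^{-\infty})$ on \emph{every} box with sides at most $L_i-w$, by \eqref{eq:pinned}. By Fannes' inequality, it gives every subset of such a box the same entropy as $\omega$, up to $o(1)$.

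\begin{lemma}\label{lem:plates}
The following statements hold.
\begin{itemize}
\item[(1)] $p_i(s,a)\approx p_i(s',a)$ for $s,s'\in[t/2,2t]$ and $a\in\{R,2R\}$.
\item[(2)] A box $X$ with sides in $[R,R+2t]$ satisfies $S(X)\lesssim\sum_ip_i(t,R)$.
\item[(3)] Let $Y,Z$ be subsets of a cube of side $2R$ that lie on opposite sides of a slab of width $t$. Then $I(Y:Z)\lesssim0$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Take a model on the torus with side $s+s'$ in direction $i$ and side $a+t$ in the others. Complementary slabs of widths $s$ and $s'$ have equal entropy. Each differs from the corresponding plate by $O(t^2R^{d-2})$ sites.

(2) Take a model on the torus whose sides exceed those of $X$ by $t$. Up to $O(t^2R^{d-2})$ sites, the complement of $X$ consists of $d$ plates of thickness $t$ and side $R$, one for each direction. Use purity and subadditivity.

(3) Let the slab be normal to direction $i$, and put $a=R^{d+1}$. Take a model $\psi$ on the torus with side $a+2t$ in direction $i$ and side $2R+t$ in the others. Let $A\supseteq Z$ be the slab of width $a$ adjacent to the given one, and let $\Sigma$ be $A$ enlarged by $t/2$ on both sides. By Lemma \ref{lem:cut} and Theorem \ref{thm:energy}, $\varphi=\psi^\Sigma$ is again a model. Its torus consists of four consecutive slabs $B,A,B',\theta A$. Here $B$ and $B'$ have width $t$, $B$ is the given slab, and $Y\subseteq\theta A$.

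By $\Theta$-invariance, the purity of $\psi$, and (1),
\[ S_\varphi(\theta A)=S_\varphi(A)=S_\psi(A)=S_\psi(A^c)\approx p_i(2t,2R)\approx p_i(t,2R). \]
Choose plates $F\subseteq B$ and $F'\subseteq B'$ of thickness $t$ and side $2R$ that face each other. They lie in a box with sides $a+2t$ and $2R$, so
\[ S_\varphi(A\cup\theta A)=S_\varphi(B\cup B')\approx S(F\cup F'). \]
Expanding in matrix units and using Proposition \ref{prop:simplex}(2), we get
\[ \|\omega_{F\cup F'}-\omega_F\otimes\omega_{F'}\|_1\leq Cq^{4|F|}|F|e^{-ca}. \]
This is $O(R^{-\infty})$, because $|F|=o(a)$. Thus $S(F\cup F')\approx2p_i(t,2R)$, and $I_\varphi(\theta A:A)\lesssim0$. Mutual information decreases under restriction, and $\varphi$ agrees with $\omega$ on the cube containing $Y\cup Z$. The claim follows.
\end{proof}

Define $\alpha_{i,j}=p_i(t,R)/(2R^{d-1})$ and the weighted perimeter
\[ P_j(X)=\sum_i\alpha_{i,j}|\partial_iX|. \]
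By Lemma \ref{lem:plates}(1) and subadditivity, $p_i(t_{j+1},2R)\approx p_i(t_j,2R)\leq2^{d-1}p_i(t_j,R)$. Hence
\begin{equation}\label{eq:alpha}
\alpha_{i,j+1}\leq\alpha_{i,j}+Cj^42^{-j}.
\end{equation}

\begin{proposition}\label{prop:cube}
Let $Y$ be a finite union of dyadic cubes of side $R$, and let $Q$ be another such cube, disjoint from $Y$. Then
\[ S(Y\cup Q)-S(Y)\approx P_j(Y\cup Q)-P_j(Y). \]
\end{proposition}
\begin{proof}
For a face $f$ of $Q$ normal to direction $i$, put $a_f=\alpha_{i,j}R^{d-1}$. Let $F_f$ be the plate of thickness $t$ attached to $f$ from outside, so that $S(F_f)=2a_f$. For a set $J$ of faces, put $F_J=\bigcup_{f\in J}F_f$.

Remove from each plate a rim of width $t$, which costs $O(t^2R^{d-2})$ sites. Each trimmed plate is separated from all the others by a slab of width $t$. So Lemma \ref{lem:plates}(3) gives $S(F_J)\approx2\sum_{f\in J}a_f$. The set $Q\cup F_J$ differs from a box by $O(t^2R^{d-2})$ sites, so Lemma \ref{lem:plates}(2) gives $S(Q\cup F_J)\lesssim\sum_fa_f$. Therefore
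\begin{equation}\label{eq:cond}
S(Q|F_J)\lesssim\sum_{f\notin J}a_f-\sum_{f\in J}a_f.
\end{equation}

Now let $J$ be the set of faces that $Q$ shares with $Y$. The right-hand side of \eqref{eq:cond} is then $P_j(Y\cup Q)-P_j(Y)$. We have $F_J\subseteq Y$, while $F_{J^c}$ is disjoint from $Y$. Weak monotonicity and strong subadditivity \cite{LR73} give
\[ -S(Q|F_{J^c})\leq S(Q|Y)\leq S(Q|F_J). \]
Apply \eqref{eq:cond} to $J$ and to $J^c$.
\end{proof}

\subsection{Arbitrary regions}

\begin{theorem}\label{thm:area}
There is a constant $C$ such that $S_\omega(X)\leq C|\partial X|$ for every $\omega\in\cG$ and every finite $X\subset\Z^d$. The same bound holds for every unit vector in the range of $\Pi_L$ and every subset $X$ of a balanced torus $L$.
\end{theorem}
\begin{proof}
We may assume $|\partial X|\geq1$. Mixing at most $N$ states raises the entropy above its average by at most $\log N$. So, for the first claim, we may take $\omega$ to be a vertex.

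Let $X_j$ be the union of the dyadic cubes $Q$ of side $R=2^j$ with $|X\cap Q|>|Q|/2$. It is empty for large $j$. Since $|X\triangle(X+v)|\leq\|v\|_1|\partial X|$, we have
\begin{equation}\label{eq:poincare}
|X\triangle X_j|\leq\sum_Q\frac{2|X\cap Q|\,|Q\setminus X|}{|Q|}\leq R^{-d}\sum_{\|v\|_\infty<R}|X\triangle(X+v)|\leq CR|\partial X|.
\end{equation}
If $v$ is $R$ times the $i$-th unit vector, then
\[ R|\partial_iX_j|=|X_j\triangle(X_j+v)|\leq2|X\triangle X_j|+R|\partial X|. \]
Thus $|\partial X_j|\leq C|\partial X|$ for all $j$.

By \eqref{eq:poincare}, $X_j$ is obtained from $X_{j+1}$ by adding or removing at most $CR^{1-d}|\partial X|$ dyadic cubes of side $R$. By Proposition \ref{prop:cube}, each cube changes $S-P_j$ by at most $Cj^4R^{d-2}$. Together with \eqref{eq:alpha}, this gives
\[ S(X_j)-P_j(X_j)\leq S(X_{j+1})-P_{j+1}(X_{j+1})+Cj^42^{-j}|\partial X| \]
for all $j\geq j_0$, where $j_0$ does not depend on $X$. Summing over $j$ yields $S(X_{j_0})\leq C|\partial X|$. By \eqref{eq:poincare}, $S(X)\leq S(X_{j_0})+C2^{j_0}|\partial X|$, which proves the first claim.

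On a torus, purity allows us to assume $|X|\leq|L|/2$. The average of $|X\triangle(X+v)|$ over all $v$ is then at least $|X|$, so $|X|\leq C\ell|\partial X|$. Cut the torus into $2^d$ congruent boxes. For a suitable position of the cuts, the pieces of $X$ have total boundary at most $|\partial X|+C|X|/\ell$. By Proposition \ref{prop:simplex}(3) and Theorem \ref{thm:local}, the state is within $Ce^{-c\ell}$ of an element of $\cG$ on each box. Subadditivity, Fannes' inequality and the first claim complete the proof.
\end{proof}

\section{Stability of the Spectral Gap}\label{sec:stability}
In this section, we prove the equivalence of uniqueness, LTQO and stability. We follow the scheme of \cite{BHM10,MZ13}: the spectral flow turns a perturbation into a sum of terms that annihilate the ground states, and this sum is bounded by the Hamiltonian. Only the second step needs a new argument.

\subsection{A relative bound from reflection positivity}
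In this subsection, we assume $\cG=\{\omega\}$. Then $m(A)=\omega(A)$, and Lemma \ref{lem:match} gives
\begin{equation}\label{eq:LTQO}
\|\Pi_LA\Pi_L-\omega(A)\Pi_L\|\leq Ce^{-c\ell}\|A\|
\end{equation}
for $A$ supported in a box with sides at most $\ell/4$. Put $p=8d$ and $R_L=\lfloor\sqrt\ell\rfloor$.

\begin{definition}
A \textbf{null family} on a balanced torus $L$ consists of self-adjoint operators $W_{x,r}$, for $x\in L$ and $1\leq r\leq R_L$, supported within distance $r$ of $x$, such that
\[ \|W_{x,r}\|\leq1,\qquad\|W_{x,r}-W_{x,r'}\|\leq r^{-p}\quad(r\leq r'),\qquad\omega(W_{x,r}^2)\leq r^{-2p}. \]
\end{definition}

\begin{proposition}\label{prop:relative}
On all large balanced tori, every null family satisfies
\[ \sum_xW_{x,R_L}\leq C\big(\hH_L+\ell^{-2d}\big). \]
\end{proposition}
\begin{proof}
By Theorem \ref{thm:energy}, there is $\ell_0$ such that $\hH_L+\ell^{-2d}\geq\frac12\ell^{-2d}$ for $\ell\geq\ell_0$. For these tori, let $b(L)<\infty$ be the least constant, at least $1$, for which the assertion holds. Let $\ell$ be large, and write $W=\sum_xW_{x,R_L}$ and $n=\lfloor\sqrt\ell\rfloor$.

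Since $L_i\geq n^2$, each side can be divided into intervals of length $n$ or $n+1$. This gives at most $Cn^d$ boxes $Q$, whose doubles are balanced. Put $b'=\max_Qb(D(Q))$. Let $Q^\circ$ consist of the sites whose $R_{D(Q)}$-neighborhood lies in $Q$. As $\sqrt n\leq R_{D(Q)}\leq2\sqrt n$, the sets $Q^\circ$ cover a fraction at least $1-Cn^{-1/2}$ of the torus.

Take the operators $W_{x,r}$ with $x\in Q^\circ$ and $r\leq R_{D(Q)}$, together with their mirror images, and put $0$ at all other sites. This is a null family on $D(Q)$, because $\omega$ is invariant under all mirrors. For any state $\rho$ on $L$, we therefore have
\[ 2^d\sum_{x\in Q^\circ}\rho\big(W_{x,R_{D(Q)}}\big)\leq b'\big(\rho^Q(\hH_{D(Q)})+n^{-2d}\big). \]
Sum over $Q$ and apply Corollary \ref{cor:chess}. Replacing $R_{D(Q)}$ by $R_L$ costs at most $|L|n^{-p/2}\leq Cn^{-d}$. Finally, average over all lattice translations of the partition, so that every site is counted with the same weight. As $\rho$ is arbitrary, we obtain
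\begin{equation}\label{eq:coarse}
W\leq(1+Cn^{-1/2})\,b'\,\big(\hH_L+Cn^{-d}\big).
\end{equation}

We now use the gap to reduce the additive error. By \eqref{eq:LTQO}, $\|W_{x,R_L}\Pi_L\|^2\leq R_L^{-2p}+Ce^{-c\ell}$. So $\|W\Pi_L\|\leq C\ell^{-3d}$, and $W\leq\Pi_L^\perp W\Pi_L^\perp+C\ell^{-3d}$. By \eqref{eq:gap},
\[ \tfrac\gamma2\Pi_L^\perp\leq\hH_L\Pi_L^\perp\leq\hH_L+Ce^{-c\ell}. \]
Compressing \eqref{eq:coarse} by $\Pi_L^\perp$ thus gives
\[ W\leq(1+Cn^{-1/2})\,b'\,\big(\hH_L+Ce^{-c\ell}\big)+C\ell^{-3d}. \]
For large $\ell$, it follows that $b(L)\leq(1+C\ell^{-1/4})b'$. The sides of the tori $D(Q)$ are at most $2\sqrt\ell+2\leq\ell/2$. Iteration therefore ends in a fixed finite set of tori, and the product of the factors stays bounded. Hence $\sup_Lb(L)<\infty$.
\end{proof}

\subsection{Local topological order and stability}
A \emph{perturbation of range $r_1$} is an operator $V=\sum_{x\in L}v_x$, where $v_x$ is self-adjoint, $\|v_x\|\leq1$, and $v_x$ is supported within distance $r_1$ of $x$. Let $N_L$ be the rank of $\Pi_L$.

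\begin{theorem}\label{thm:stability}
For a gapped reflection positive interaction, the following statements are equivalent:
\begin{enumerate}
\item $\cG$ consists of a single state.
\item There is a state $\omega$ such that, on large balanced tori,
\[ \|\Pi_LA\Pi_L-\omega(A)\Pi_L\|\leq C\ell^Ce^{-cw}\|A\| \]
whenever $1\leq w\leq\ell/4$ and $A$ is supported in a box with sides at most $L_i-w$.
\item For every $r_1$ there is $s_0>0$ with the following property. On all large balanced tori, for every perturbation $V$ of range $r_1$ and all $|s|\leq s_0$, the lowest $N_L$ eigenvalues of $H_L+sV$ are separated from the others by at least $\gamma/2$. Their spread tends to $0$ as $\ell\to\infty$, uniformly in $V$ and $s$.
\end{enumerate}
In this case, the spread is $O(\ell^{-\infty})$. All three statements hold if $N=1$.
\end{theorem}
\begin{proof}
Theorem \ref{thm:local} and Proposition \ref{prop:simplex}(3) show that (1) implies (2). If (2) holds, then $\pi(A)$ is the scalar $\omega(A)$, which gives (1). If $N=1$, then (1) holds by Proposition \ref{prop:simplex}(2).

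$(1)\Rightarrow(3)$. We may take $s\geq0$, and constants may now depend on $r_1$. Put $H_s=H_L+sV$. Suppose that the separation is at least $\gamma/2$ for all $s\in[0,s_1]$, where $s_1\leq s_0\leq1$. Let $\Pi_s$ be the spectral projection of the lowest $N_L$ eigenvalues. We show that the separation is in fact at least $2\gamma/3$ on this interval, if $s_0$ is small and $\ell$ is large. Continuity of the eigenvalues then allows us to take $s_1=s_0$.

Write $A_x^{(r)}$ for the normalized partial trace of $A_x$ over the sites at distance more than $r$ from $x$. Call a family $(A_x)$ \emph{almost local} if it is bounded and $\|A_x-A_x^{(r)}\|=O(r^{-\infty})$, uniformly in $x,L,V,s$. Fix a real, even Schwartz function $f$ of integral $1$ whose Fourier transform is supported in $(-\gamma/2,\gamma/2)$, and put
\[ \mathcal F_s(A)=\int f(t)e^{itH_s}Ae^{-itH_s}dt. \]
Then $\mathcal F_s(H_s)=H_s$, and every $\mathcal F_s(A)$ commutes with $\Pi_s$. We use the following properties of the spectral flow \cite{HW05,BMNS12,NSY19}, which require only the gap along the path. There are unitaries $U_s$ with $U_0=\I$, $\Pi_s=U_s\Pi_LU_s^\dagger$ and $\partial_sU_s=i(\sum_xD_{s,x})U_s$, where $(D_{s,x})$ is almost local. The maps $A\mapsto U_s^\dagger AU_s$ and $\mathcal F_s$ preserve almost locality.

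We have $U_s^\dagger H_sU_s=H_L+\sum_xW_x$, where
\[ W_x=U_s^\dagger\mathcal F_s(\varPhi_x+sv_x)U_s-\mathcal F_0(\varPhi_x). \]
This family is almost local and commutes with $\Pi_L$. Moreover, $\|W_x\|\leq Cs$. Indeed, $\sum_y\|[D_{s,y},A_x]\|\leq C$ for an almost local family, so $\|U_s^\dagger A_xU_s-A_x\|\leq Cs$. Also, Duhamel's formula and the Lieb--Robinson bound give
\[ \|\mathcal F_s(\varPhi_x)-\mathcal F_0(\varPhi_x)\|\leq Cs\int|f(t)|(1+|t|)^{d+1}dt. \]
With $\kappa=\sqrt s$, it follows that $\|W_x-W_x^{(r)}\|\leq C\min(s,r^{-2p})\leq C\kappa r^{-p}$.

Put $a_x=\omega(W_x^{(R_L)})$. Since $W_x$ commutes with $\Pi_L$, \eqref{eq:LTQO} gives
\begin{equation}\label{eq:kill}
\|(W_x-a_x)\Pi_L\|\leq\|W_x-W_x^{(R_L)}\|+C\kappa e^{-c\ell}.
\end{equation}
Hence $\|(W_x^{(r)}-a_x)\Pi_L\|\leq C\kappa r^{-p}$ for $r\leq R_L$. Using \eqref{eq:LTQO} again, we get $\omega((W_x^{(r)}-a_x)^2)\leq C\kappa^2r^{-2p}$. So the operators $-(W_x^{(r)}-a_x)/(C\kappa)$ form a null family. By Proposition \ref{prop:relative}, the operator $W'=\sum_x(W_x-a_x)$ satisfies
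\[ W'\geq-C\kappa(\hH_L+1). \]
Up to an additive constant, $H_s$ is unitarily equivalent to $\hH_L+W'$, which commutes with $\Pi_L$. On the range of $\Pi_L$, its norm is $O(\ell^{-\infty})$, by \eqref{eq:kill} and Proposition \ref{prop:simplex}(3). On the complement it is at least $3\gamma/4$ for small $s_0$ and large $\ell$, by \eqref{eq:gap}. This proves (3), with the stated spread.

$(3)\Rightarrow(1)$. Suppose that $\omega_1(A)-\omega_2(A)=a>0$ for some $\omega_1,\omega_2\in\cG$ and some local self-adjoint $A$ with $\|A\|\leq1$. Let $V$ be the sum of the $n=2^{-d}|L|$ translates of $A$ under $2\Z^d$. By Corollary \ref{cor:fold}, \eqref{eq:pinned} and \eqref{eq:gap}, there are states supported in $\Pi_L$ in which $V/n$ has expectation $\omega_1(A)+o(1)$ and $\omega_2(A)+o(1)$. Take $s=\kappa/n$ with $\kappa$ small and fixed, so that $\|sV\|\leq\kappa$. First-order perturbation theory gives a spread of at least $a\kappa-C\kappa^2-o(1)$. This contradicts (3).
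\end{proof}

\section{Examples: Antiferromagnets and Toric Codes in a Field}\label{sec:examples}
We verify Definition \ref{def:RP} for two families that are not frustration-free in general. In both, each term is shared equally among the unit cubes containing its support.

\subsection{Heisenberg antiferromagnets}
For any spin, consider
\[ H=\sum_{\langle x,y\rangle}J_{xy}\,\mathbf S_x\cdot\mathbf S_y+D\sum_x(S^3_x)^2,\qquad J_{xy}\geq0,\quad D\in\mathbb R. \]
We allow the coupling on an edge in direction $i$ to depend on $i$ and on the parity of the $i$-th coordinate of its lower endpoint. This includes arrays of coupled dimers, plaquettes and chains. Rotate the spins on one sublattice by $\pi$ about the second axis. Then $\mathbf S_x\cdot\mathbf S_y$ becomes $-\sum_a\overline{S^a}\otimes S^a$. All terms are now real, so \eqref{eq:RP} holds.

\subsection{Toric codes in a field}
Give each edge $b$ of $\Z^d$ two qubits, one at each endpoint. Label the $2d$ qubits at a site by the direction and the parity of their edge, so that reflections preserve the labels. For $b=\{x,y\}$, put $X_b=X_{b,x}X_{b,y}$, and consider
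\[ H=-\sum_{b=\{x,y\}}\big(Z_{b,x}Z_{b,y}+g_1X_b+g_2(Z_{b,x}+Z_{b,y})\big)-\sum_x\prod_{b\ni x}Z_{b,x}-\sum_P\prod_{b\in\partial P}X_b, \]
where $P$ runs over the plaquettes, $g_1\geq0$ and $g_2\in\mathbb R$. On the invariant subspace $Z_{b,x}Z_{b,y}=1$, this is the $d$-dimensional toric code \cite{Kit03} in a magnetic field. Each term that crosses a mirror is minus the product of a real operator with its mirror image, so \eqref{eq:RP} holds.

For both families, Theorems \ref{thm:area} and \ref{thm:stability} apply at every value of the parameters at which Definition \ref{def:gap} holds. No gapped path to a solvable point is required.

\begin{thebibliography}{BMNS12}
\bibitem[AAG22]{AAG22} A. Anshu, I. Arad and D. Gosset. An area law for 2D frustration-free spin systems. \emph{Proceedings of STOC}, 2022.
\bibitem[BC15]{BC15} F. G. S. L. Brand\~ao and M. Cramer. Entanglement area law from specific heat capacity. arXiv:1409.5946.
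\bibitem[BHM10]{BHM10} S. Bravyi, M. B. Hastings and S. Michalakis. Topological quantum order: stability under local perturbations. \emph{J. Math. Phys.} 51:093512, 2010.
\bibitem[BMNS12]{BMNS12} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims. Automorphic equivalence within gapped phases of quantum lattice systems. \emph{Commun. Math. Phys.} 309:835, 2012.
\bibitem[Cho14]{Cho14} J. Cho. Sufficient condition for entanglement area laws in thermodynamically gapped spin systems. arXiv:1404.7616.
\bibitem[FILS78]{FILS78} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Commun. Math. Phys.} 62:1, 1978.
\bibitem[Gro26]{Gro26} T. Grover. Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states. arXiv:2611.07400.
\bibitem[Has07]{Has07} M. B. Hastings. An area law for one dimensional quantum systems. arXiv:0705.2024.
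\bibitem[HK06]{HK06} M. B. Hastings and T. Koma. Spectral gap and exponential decay of correlations. \emph{Commun. Math. Phys.} 265:781, 2006.
\bibitem[HW05]{HW05} M. B. Hastings and X.-G. Wen. Quasiadiabatic continuation of quantum states. \emph{Phys. Rev. B} 72:045141, 2005.
\bibitem[Kit03]{Kit03} A. Kitaev. Fault-tolerant quantum computation by anyons. \emph{Ann. Phys.} 303:2, 2003.
\bibitem[KLS88]{KLS88} T. Kennedy, E. H. Lieb and B. S. Shastry. Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets. \emph{J. Stat. Phys.} 53:1019, 1988.
\bibitem[Lie73]{Lie73} E. H. Lieb. Convex trace functions and the Wigner--Yanase--Dyson conjecture. \emph{Adv. Math.} 11:267, 1973.
\bibitem[LR73]{LR73} E. H. Lieb and M. B. Ruskai. Proof of the strong subadditivity of quantum-mechanical entropy. \emph{J. Math. Phys.} 14:1938, 1973.
\bibitem[Lu26]{Lu26} S. Lu. Bridging gaps with tensor networks: from the Haldane gap and beyond. arXiv:2611.11049.
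\bibitem[Mas09]{Mas09} L. Masanes. Area law for the entropy of low-energy states. \emph{Phys. Rev. A} 80:052104, 2009.
\bibitem[MZ13]{MZ13} S. Michalakis and J. P. Zwolak. Stability of frustration-free Hamiltonians. \emph{Commun. Math. Phys.} 322:277, 2013.
\bibitem[NPW26]{NPW26} P. Naaijkens, D. Penneys and D. Wallick. Local topological order, Haag duality, and reflection positivity. arXiv:2605.10693.
\bibitem[NSY19]{NSY19} B. Nachtergaele, R. Sims and A. Young. Quasi-locality bounds for quantum lattice systems. I. \emph{J. Math. Phys.} 60:061101, 2019.
\bibitem[Ope26a]{OAI26a} OpenAI. A two-dimensional area law from a global spectral gap. Preprint, github.com/openai/math, 2026.
\bibitem[Ope26b]{OAI26b} OpenAI. The periodic spin-one Haldane gap. Preprint, github.com/openai/math, 2026.
\bibitem[SM16]{SM16} B. Swingle and J. McGreevy. Renormalization group constructions of topological quantum liquids and beyond. \emph{Phys. Rev. B} 93:045127, 2016.
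\bibitem[Suz85]{Suz85} M. Suzuki. Transfer-matrix method and Monte Carlo simulation in quantum spin systems. \emph{Phys. Rev. B} 31:2957, 1985.
\bibitem[Tas26]{Tas26} H. Tasaki. On the uniqueness of translation-invariant ground states of the $S=1$ Heisenberg and $J$--$D$ antiferromagnetic chains. arXiv:2610.34330.
\bibitem[ZL25]{ZL25} Z. Zhao and Z. Liu. Topological orders from reflection positive frustration-free Hamiltonians. arXiv:2510.20662.
\end{thebibliography}
\end{document}
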